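# Global solutions of Wheeler–Feynman electrodynamics in three dimensions from Newtonian initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Wheeler–Feynman equations for point charges are neutral differential equations with unbounded, state-dependent, retarded and advanced arguments. We prove that two charges in $\mathbb R^3$ have a global motion with prescribed initial positions and velocities if their relative angular momentum is large, or if they repel and their internal energy is small. The solution is unique among those with bounded acceleration that stay away from the speed of light and from very short distances. Up to constants, the conditions on the data are also necessary for such a solution to exist. The result covers relativistic scattering, slow head-on repulsion, and bound states of arbitrary eccentricity. We also construct global solutions for any number of charges.

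## 1. The problem and the results

### 1.1 The equations

We use Gaussian units with speed of light $1$. Fix $N\ge2$ masses $m_i>0$ and charges $e_i\neq0$, and put $k_{ij}=e_ie_j$. For $x=(x_1,\dots,x_N)\in C^2(\mathbb R,\mathbb R^{3N})$ write
$$v_i=\dot x_i,\quad a_i=\ddot x_i,\quad \gamma_i=(1-|v_i|^2)^{-1/2},\quad r_{ij}=|x_i-x_j|,\quad r=\min_{i\ne j}r_{ij}.$$
On $\mathbb R^{3N}$ we use the norm $|x|=\max_i|x_i|$. For $0<\beta<1$, call $x$ a *$\beta$-motion* if $|\dot x|\le\beta$ at all times.

For $i\neq j$ and $\sigma=\pm1$, the contraction principle gives a unique $s=s_{ij}^\sigma(t)$ with
$$s=t+\sigma|x_i(t)-x_j(s)|.$$
This is the advanced ($\sigma=1$) or retarded ($\sigma=-1$) time. Suppressing the indices $i,j,\sigma$, put
$$R=|s-t|,\quad n=\frac{x_i(t)-x_j(s)}R,\quad v=v_i(t),\quad w=v_j(s),\quad b=a_j(s).$$
The Liénard–Wiechert fields per unit charge are
$$E=\frac{(1-|w|^2)(n+\sigma w)+R\,n\times((n+\sigma w)\times b)}{R^2(1+\sigma n\cdot w)^3},\qquad B=-\sigma\, n\times E. \tag{1}$$
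The Wheeler–Feynman, or Fokker–Schwarzschild–Tetrode, equations [15] are
$$\frac d{dt}(m_i\gamma_iv_i)=\sum_{j\ne i}\sum_{\sigma=\pm1}\frac{k_{ij}}2\,(E+v\times B). \tag{2}$$
A *solution* is a $\beta$-motion, for some $\beta<1$, that has $r>0$ and satisfies (2) for all $t\in\mathbb R$. Its *Cauchy data* are $(x(0),\dot x(0))$.

### 1.2 What was known

Driver [8] asked when, if ever, the two-body problem for (2) has a unique solution. Deckert and Hinrichs [4] state that even global existence is an open problem; see also the account in [3]. The best earlier results that I know are these.

* **Explicit solutions.** Schild [13] found circular orbits.
* **Existence on a line.** Bauer [1] proved global existence for two like charges on a straight line with prescribed asymptotic data. Bauer, Deckert, Dürr and Hinrichs [3] gave a second proof, using the half-line solutions of [4]. On a line the acceleration term in (1) vanishes, so the equations are not neutral.
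* **Uniqueness.** Driver [8] proved existence and uniqueness for two identical charges moving symmetrically on a line, initially at rest and far apart. See also [10].
* **Three dimensions.** Bauer, Deckert and Dürr [2] proved existence for *extended* charges, with the equations imposed on a *finite* time interval. De Luca [5] studied a variational boundary value problem on finite segments.

For purely retarded interactions there are results of Driver [7], Eder [9], Zhdanov [17], and Deckert and Hinrichs [4]. Persistence theorems such as [16] treat nondegenerate periodic orbits, which the isolated Kepler problem does not have.

### 1.3 New results

Let $\mathcal S(\beta,\rho,\Lambda)$ be the set of solutions that are $\beta$-motions and satisfy
$$\sup_t|a(t)|<\infty,\qquad \rho\le r_{ij}(t)\le\Lambda\, r(t)\quad\text{for all }t\text{ and }i\ne j.$$
No particular bound on the acceleration is required. For $N=2$ we take $\Lambda=1$ and write $\mathcal S(\beta,\rho)$. All constants below may depend on $N$, the masses and the charges.

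**Theorem 1 (uniqueness and stability).** *For every $\beta<1$ and $\Lambda\ge1$ there is $\rho_0=\rho_0(\beta,\Lambda)\ge2$ with the following property. Let $\rho\ge\rho_0$ and $x,\tilde x\in\mathcal S(\beta,\rho,\Lambda)$. Put $q=\min(r,\tilde r)$ and $d_l=|x^{(l)}-\tilde x^{(l)}|$. Then*
$$\Big(\frac{d_0}q+d_1+q\,d_2\Big)(t)\le 6\,e^{3|t|/\rho}\Big(\frac{d_0}q+d_1\Big)(0). \tag{3}$$
*In particular, a solution in this class is determined by its Cauchy data.*

The class is invariant under time translation. So (3) at $t=0$ shows that its members all solve one ordinary differential equation $\ddot x=\mathcal A(x,\dot x)$ with $\mathcal A$ Lipschitz.

For $N=2$ write
$$k=k_{12},\quad m=m_1+m_2,\quad y=x_1-x_2,\quad u=v_1-v_2,\quad \ell=|y\times u|.$$
Consider two conditions on the Cauchy data:
$$(\mathrm I_K)\quad \ell\ge K,\qquad\qquad(\mathrm{II}_K)\quad k>0\ \text{ and }\ |u|^2+1/r\le1/K.$$

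**Theorem 2 (two charges).**

(a) *For every $\beta_0<1$ there is $\beta_1<1$ with the following property. For all $\beta\in(\beta_1,1)$ and $\rho\ge\rho_0(\beta,1)$ there is $K$ such that any Cauchy data with speeds at most $\beta_0$ that satisfy $(\mathrm I_K)$ or $(\mathrm{II}_K)$ belong to exactly one solution in $\mathcal S(\beta,\rho)$.*

(b) *Conversely, for all $\beta<1$ and $K>0$ there is $\rho$ such that the Cauchy data of every solution in $\mathcal S(\beta,\rho)$ satisfy $(\mathrm I_K)$ or $(\mathrm{II}_K)$.*

Restoring the speed of light $c$ gives the following consequence. Take $\beta_0=1/2$ and fix $\beta$ as in (a).

**Corollary.** *Fix Cauchy data for two charges at distinct points. If the charges are opposite, assume $\ell\ne0$. For all sufficiently large $c$ there is exactly one global solution with these data that has bounded accelerations, speeds at most $\beta c$, and separation at least $\rho_0/c^2$.*

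*If the Kepler energy $\frac{m_1m_2}{2m}|u|^2+k/r$ of the data is negative, the solution is a bound state: for all $t\in\mathbb R$ its separation lies between two positive constants independent of $c$.*

The excluded data are exactly those whose Kepler orbit has a collision.

**Theorem 3 (any number of like charges).** *Let all $k_{ij}>0$. There are $\varepsilon_0,C>0$ such that any Cauchy data with*
$$H:=\sum_i\tfrac12m_i|v_i|^2+\sum_{i<j}k_{ij}/r_{ij}=\varepsilon^2,\qquad 0<\varepsilon\le\varepsilon_0,$$
*belong to a solution with $|\dot x|\le C\varepsilon$, $1/r\le C\varepsilon^2$ and $\int_{\mathbb R}|a|\,dt\le C\varepsilon$.*

**Theorem 4 (relativistic scattering, any signs).** *Let the velocities $\bar v_i$ be distinct, with $|\bar v_i|<\beta<1$. Suppose that the free motions $\bar x_i+t\bar v_i$, $t\in\mathbb R$, do not collide. There is $\Lambda$ such that, for all large $L$, the Cauchy data $(L\bar x,\bar v)$ belong to exactly one solution in $\mathcal S(\beta,\rho_0,\Lambda)$. It satisfies $|a(t)|\le C(L+|t|)^{-2}$.*

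These theorems concern the exact equations (2), for point charges and all times, with no symmetry assumption. They do not cover encounters at distances comparable to the classical radii $|k_{ij}|/m_i$, which the one-dimensional results [1, 3] allow. I do not claim uniqueness outside the classes $\mathcal S$, nor in Theorem 3 when $N\ge3$.

### 1.4 Method

The starting point is Rezounenko's treatment of parabolic equations with state-dependent delay [12], which builds on Walther [14]. One restricts to functions with a fixed Lipschitz bound in time, but measures their distance in a weaker metric. Evaluation at a state-dependent time is then Lipschitz in that metric. If necessary, one cuts off the nonlinearity to make the restricted set invariant.

We apply this to accelerations on the whole time axis. For uniqueness, the weak metric carries an exponential weight, as in the Ryabov–Driver theory of small delays [6]. Our weight counts light-crossing times, and in that variable the delays are bounded. For existence, we remove the cutoff using conservation laws that go back to Fokker and to Wheeler and Feynman [15]. We derive them in a form that only requires the equations to hold at the time considered.

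**Conventions.** Constants $C$, and those implicit in $O(\cdot)$, may depend on $\beta$, $\beta_1$ and $\Lambda$. They never depend on $t,\rho,K,\varepsilon$ or $L$. We write $f\asymp g$ for $g/C\le f\le Cg$.

## 2. Light-cone estimates

The equation $\frac d{dt}(m_i\gamma_iv)=F$ is equivalent to $a_i=(m_i\gamma_i)^{-1}(F-(v\cdot F)v)$. Hence (2) is equivalent to $a=A[x]$, where
$$A_i[x](t)=\sum_{j\ne i}\sum_\sigma\frac{k_{ij}}{2m_i}\left(\frac{G_\sigma(n,v,w)}{R^2}+\frac{Q_\sigma(n,v,w)\,b}{R}\right). \tag{4}$$
The vectors $G_\sigma$ and matrices $Q_\sigma$ are smooth for $|n|=1$ and $|v|,|w|<1$. They are therefore bounded and Lipschitz for $|v|,|w|\le\beta$. Also $G_\sigma(n,0,0)=n$.

**Lemma 1.** *Let $x$ be a $\beta$-motion and $s=s_{ij}^\sigma(t)$.*

(a) *For every $t'$ between $t$ and $s$, $\ (1-\beta)R\le r_{ij}(t')\le(1+\beta)R$.*

(b) *We have $s_{ji}^{-\sigma}(s)=t$. Where $r_{ij}(t)>0$, the function $s$ is $C^2$ and*
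$$\dot s=\frac{1+\sigma n\cdot v}{1+\sigma n\cdot w}\asymp1,\qquad|\dot R|\le C,\qquad|\dot n|\le C/R.$$

(c) *If $\tilde x$ is another $\beta$-motion, then*
$$|s-\tilde s|=|R-\tilde R|\le|Rn-\tilde R\tilde n|\le\frac{|x_i-\tilde x_i|(t)+|x_j-\tilde x_j|(s)}{1-\beta}.$$

*Proof.* (a) The vectors $x_i(t)-x_j(s)$ and $x_i(t')-x_j(t')$ differ by at most $\beta|t-t'|+\beta|t'-s|=\beta R$.

(b) This follows from the uniqueness of $s$ and the implicit function theorem.

(c) The middle term is at most the numerator on the right plus $|\tilde x_j(s)-\tilde x_j(\tilde s)|$. The last quantity is at most $\beta|s-\tilde s|\le\beta|Rn-\tilde R\tilde n|$. ∎

**Lemma 2.** *Let $x$ be a $\beta$-motion.*

(a) *Where $r(t)>0$,*
$$|A[x](t)|\le Cr(t)^{-2}+Cr(t)^{-1}\max_{i,j,\sigma}|a(s_{ij}^\sigma(t))|.$$

(b) *If $\sup|a|$ and $\operatorname{Lip}a$ are at most $C_1$, then $A[x]$ is locally Lipschitz on $\{t:r(t)>1\}$. There $|A[x]|+|\frac d{dt}A[x]|\le C/r$ almost everywhere, with $C$ depending also on $C_1$.*

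(c) *If $\beta$-motions $x^\nu$ converge to $x$ in $C^2_{\rm loc}$, then $A[x^\nu](t)\to A[x](t)$ whenever $r(t)>0$.*

*Proof.* Lemma 1(a) gives $R\ge r(t)/2$, which proves (a). For (b), differentiate (4), using Lemma 1(b) and the resulting bounds $|\dot v|,|\dot w|,|\dot b|\le C$. For (c), Lemma 1(c) gives $s^\nu\to s$, so every argument in (4) converges. ∎

All our existence proofs take place in the set
$$\mathcal K=\{h:\mathbb R\to\mathbb R^{3N}:\ \sup|h|\le1,\ \operatorname{Lip}h\le1\},$$
with the topology of locally uniform convergence.

**Lemma 3.** *Let $\mathcal K'\subset\mathcal K$ be nonempty, closed and convex. Suppose that $T:\mathcal K'\to\mathcal K'$ satisfies $Th^\nu\to Th$ pointwise whenever $h^\nu\to h$. Then $T$ has a fixed point.*

*Proof.* By Arzelà–Ascoli, $\mathcal K'$ is compact in the Fréchet space $C(\mathbb R,\mathbb R^{3N})$. Pointwise convergence in $\mathcal K$ is locally uniform, so $T$ is continuous. By the Schauder–Tychonoff theorem, a continuous self-map of a nonempty compact convex subset of a Fréchet space has a fixed point. ∎

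## 3. Proof of Theorem 1

For $x\in\mathcal S(\beta,\rho,\Lambda)$, Lemma 1(a) gives
$$R/C_0\le r(t')\le2R\quad\text{for }t'\text{ between }t\text{ and }s,\qquad C_0:=\Lambda/(1-\beta). \tag{5}$$
We first show that the Lipschitz bound needed for the method holds automatically.

**Lemma 4.** *If $\rho$ is large, every $x\in\mathcal S(\beta,\rho,\Lambda)$ is $C^3$ and satisfies $|a|+|\dot a|\le C/r^2$.*

*Proof.* Keep $x$ fixed and read (4) as a linear equation $a=\phi+\mathcal Ma$. Here $\phi$ collects the terms containing $G_\sigma$, and
$$(\mathcal Mh)_i(t)=\sum_{j,\sigma}M_{ij}^\sigma(t)\,h_j(s_{ij}^\sigma(t)),\qquad|\phi|\le C/r^2,\qquad|M_{ij}^\sigma|\le C/r.$$
On the space $C_b$ of bounded continuous functions, $\|\mathcal M\|\le C/\rho\le1/2$. Since $a\in C_b$, we get $a=\sum_{l\ge0}\mathcal M^l\phi$ and $\sup|a|\le C/\rho^2\le1$.

This bound and Lemma 1(b) show that $\phi$ and $M_{ij}^\sigma$ are $C^1$, with $|\dot\phi|\le C/r^2$ and $|\dot M_{ij}^\sigma|\le C/r$. So $\|\mathcal M\|\le C/\rho\le1/2$ on $C_b^1$ as well, and the series converges there.

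Thus $\omega:=|a|+|\dot a|\le C$. The equation and its derivative give
$$\omega(t)\le Cr(t)^{-2}+Cr(t)^{-1}\max_{i,j,\sigma}\omega(s_{ij}^\sigma(t)).$$
One application yields $\omega\le C/r$. Since $r(s)\asymp r(t)$ by (5), a second yields $\omega\le C/r^2$. ∎

Now take $x,\tilde x$ as in the theorem. The function $q\ge\rho$ is $2$-Lipschitz. Define
$$\Delta=\frac{d_0}q+d_1+qd_2,\qquad\tau(t)=\int_0^t\frac{dt'}{q(t')},\qquad\Delta^*(t)=\sup_{|\tau(t')-\tau(t)|\le C_0}\Delta(t').$$

**Step 1: the Lipschitz estimate.** We claim that
$$q(t)\,d_2(t)\le\frac C\rho\,\Delta^*(t). \tag{6}$$
In this step $q$ and $\Delta^*$ without an argument are evaluated at $t$.

If $d_0(t)\ge q$, then $\Delta^*\ge1$, while $qd_2(t)\le C/q$ by Lemma 4. So (6) holds.

Otherwise $|r(t)-\tilde r(t)|\le2q$, so $r(t)\asymp\tilde r(t)\asymp q$. Fix one term $(i,j,\sigma)$ of (4). By (5), $R\asymp\tilde R\asymp q$. The quantities in (6) are symmetric in $x$ and $\tilde x$, so for this term we may assume $R\le\tilde R$. Then $s$ lies between $t$ and $\tilde s$.

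Applying (5) to both motions gives $R/C_0\le q(t')\le2R$ for $t'$ between $t$ and $s$. Hence $q(s)\asymp q$ and $|\tau(s)-\tau(t)|\le C_0$, so $\Delta(s)\le\Delta^*$. Lemma 1(c) now gives
$$|s-\tilde s|=|R-\tilde R|\le Cq\Delta^*,\qquad|n-\tilde n|\le C\Delta^*.$$
Between $s$ and $\tilde s$ we have $\tilde r\ge q/C$ by (5). Lemma 4, applied to $\tilde x$, therefore gives
$$|w-\tilde w|\le d_1(s)+Cq^{-2}|s-\tilde s|\le C\Delta^*,$$
$$|b-\tilde b|\le d_2(s)+Cq^{-2}|s-\tilde s|\le C\Delta^*/q.$$
Also $|v-\tilde v|\le\Delta^*$ and $|b|,|\tilde b|\le C/q^2$. The corresponding terms of $A[x](t)$ and $A[\tilde x](t)$ thus differ by at most $C\Delta^*/q^2$. Summing the terms proves (6).

**Step 2: the weak metric.** Put
$$W=e^{3|\tau|},\qquad\Gamma=\sup_t\frac{q(t)d_2(t)}{W(t)},\qquad\delta=\frac{d_0(0)}{q(0)}+d_1(0).$$
By Lemma 4, $\Gamma<\infty$. For $t>0$ we have $\dot W=3W/q$, and $\frac d{dt}(qW)=(\dot q+3)W\ge W$ almost everywhere. Therefore
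$$d_1(t)\le\delta+\Gamma\int_0^t\frac Wq\le(\delta+\Gamma)W(t),$$
$$d_0(t)\le(\delta+\Gamma)\Big(q(0)+\int_0^tW\Big)\le(\delta+\Gamma)\,q(t)W(t).$$
The same final bounds hold for $t<0$. So $\Delta\le3(\delta+\Gamma)W$ and $\Delta^*\le3e^{3C_0}(\delta+\Gamma)W$.

By (6), $\Gamma\le(C/\rho)(\delta+\Gamma)$. For large $\rho$ this gives $\Gamma\le\delta$, hence $\Delta\le6\delta W$. Since $|\tau(t)|\le|t|/\rho$, this proves (3). ∎

## 4. Conservation laws for two charges

In this section $N=2$ and $x$ is any $\beta$-motion, not necessarily a solution.

Let $\langle\cdot,\cdot\rangle$ be the Minkowski product of signature $(+,-,-,-)$. Absolute values of four-vectors and their exterior products denote Euclidean norms. Put
$$z_i=(t,x_i(t)),\qquad p_i=m_i\gamma_i\dot z_i.$$
Where $r(t)>0$, let $f_i^\sigma(t)=(v\cdot F,F)$, where $F=\frac k2(E+v\times B)$ is the corresponding term in (2). Then $\langle f_i^\sigma,\dot z_i\rangle=0$, and (2) at time $t$ says
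$$\dot p_i(t)=f_i^+(t)+f_i^-(t).$$

### 4.1 Action and reaction

Fix $\sigma$, let $s=s_\sigma(t):=s_{12}^\sigma(t)$, and denote $d/dt$ by a prime. Put
$$Y=z_1(t),\quad Z=z_2(s(t)),\quad X=Y-Z,\quad U=Y',\quad V=Z',\quad g=\langle U,V\rangle.$$
Differentiating $\langle X,X\rangle=0$ gives
$$D:=\langle X,V\rangle=\langle X,U\rangle=-\sigma R(1+\sigma n\cdot v).$$
Set $\kappa=-\sigma k/2$, so that $\kappa/D=k/(2|D|)$, and set $\psi=g/D^2$. Define
$$\pi_\sigma=\kappa\Big(\frac{U+V}D-\psi X\Big),\qquad\mu_\sigma=\kappa\Big(\frac{Y\wedge V+Z\wedge U}D-\psi\,Z\wedge Y\Big).$$
These are $C^1$ where $r>0$.

**Lemma 5.** *Let $f=f_1^\sigma(t)$ and $\hat f=s'f_2^{-\sigma}(s)$. Where $r(t)>0$,*
$$f+\hat f=-\pi_\sigma',\qquad Y\wedge f+Z\wedge\hat f=-\mu_\sigma'.$$

*Proof.* The covariant form of (1) is the field tensor
$$\frac1{|D|}\left(\frac{X\wedge V'}D+\frac{\langle V,V\rangle-\langle X,V'\rangle}{D^2}\,X\wedge V\right),\qquad D=\langle X,V\rangle;$$
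compare [11, §14.1]. This expression is unchanged by an increasing reparametrization of the source. For $X=R(-\sigma,n)$, $V=(1,w)$ and $V'=(0,b)$, its electric and magnetic parts are (1).

The force $f$ is $k/2$ times this tensor applied to $U$, where $(X\wedge V)U=\langle V,U\rangle X-\langle X,U\rangle V$. Differentiating $D=\langle X,V\rangle$ gives $\langle V,V\rangle-\langle X,V'\rangle=g-D'$. Hence
$$f=\kappa\big(-(V/D)'-\psi V+\alpha_1X\big),\qquad\alpha_1=\frac{\langle U,V'\rangle}{D^2}+\frac{g(g-D')}{D^3}.$$
By Lemma 1(b), $\hat f$ is obtained by exchanging the particles. This replaces $(X,U,V,D,\kappa)$ by $(-X,V,U,-D,-\kappa)$, so
$$\hat f=\kappa\big(-(U/D)'+\psi U+\alpha_2X\big),\qquad\alpha_2=\frac{\langle U',V\rangle}{D^2}-\frac{g(g+D')}{D^3}.$$
Since $\alpha_1+\alpha_2=\psi'$ and $U-V=X'$, adding the two formulas gives the first identity. The second follows in the same way from
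$$Y\wedge X=Z\wedge X=Z\wedge Y,\qquad(Z\wedge Y)'=Z\wedge U-Y\wedge V,$$
$$\Big(\frac{Y\wedge V+Z\wedge U}D\Big)'=Y\wedge(V/D)'+Z\wedge(U/D)'.\qquad∎$$

If $r(t)>0$, then $r>0$ on $I(t):=[s_-(t),s_+(t)]$ by Lemma 1(a). So we may define
$$P(t)=p_1+p_2+\sum_\sigma\Big(\pi_\sigma+\int_t^{s_\sigma(t)}f_2^{-\sigma}\,dt'\Big),$$
$$J(t)=z_1\wedge p_1+z_2\wedge p_2+\sum_\sigma\Big(\mu_\sigma+\int_t^{s_\sigma(t)}z_2\wedge f_2^{-\sigma}\,dt'\Big).$$
Lemma 5 gives
$$\dot P=\sum_i(\dot p_i-f_i^+-f_i^-),\qquad\dot J=\sum_iz_i\wedge(\dot p_i-f_i^+-f_i^-), \tag{7}$$
with every term on the right evaluated at $t$. Thus **$P$ and $J$ are constant on any interval on which (2) holds, even if (2) fails outside that interval.** The same is true of
$$\mathcal L=|P\wedge J|,\qquad\mathcal E=\langle P,P\rangle-m^2.$$

### 4.2 Comparison with instantaneous quantities

**Lemma 6.** *Suppose that $|a|\le C/r^2$ wherever $r>0$. Put $\theta=|u|+1/r$. At every time with $r\ge1$,*
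$$P=p_1+p_2+O(1/r), \tag{8}$$
$$\ell/C-C\le\mathcal L\le C\ell+C, \tag{9}$$
$$\mathcal E=2\big(\langle p_1,p_2\rangle-m_1m_2\big)+\frac{mk}{\gamma_1}\sum_\sigma\frac1{|D_\sigma|}+O(\theta/r). \tag{10}$$
*Here $\langle p_1,p_2\rangle-m_1m_2\asymp|u|^2$ and $|D_\sigma|\asymp r$. If $k>0$ and $r$ exceeds a sufficiently large constant, then*
$$\mathcal E\asymp|u|^2+1/r. \tag{11}$$

*Proof.* Fix $t$ and write $r=r(t)$. By Lemma 1(a), the separation is comparable to $r$ on $I(t)$, and also at the advanced and retarded times of points of $I(t)$. So $|f_2^\pm|\le C/r^2$ on $I(t)$, an interval of length $O(r)$. Moreover $|D_\sigma|\asymp r$, $|X|\le Cr$ and $|U|,|V|\le C$. This proves (8).

Moving the origin of space-time to a point $o$ replaces $\mu_\sigma$ by $\mu_\sigma-o\wedge\pi_\sigma$, and hence $J$ by $J-o\wedge P$. It leaves $P\wedge J$ unchanged. Choose $o=z_2(t)$. All position vectors in $J(t)$ are then $O(r)$, so $J=(0,y)\wedge p_1+O(1)$. With (8) this gives
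$$P\wedge J=(0,y)\wedge p_1\wedge p_2+O(1)=m_1m_2\gamma_1\gamma_2\,(0,y)\wedge(0,u)\wedge(1,v_2)+O(1).$$
The last exterior product has norm $(\ell^2+((y\times u)\cdot v_2)^2)^{1/2}\asymp\ell$. This proves (9).

For (10), note that $p_1+p_2=m\gamma_1U+O(|u|)$ and
$$\langle U,\pi_\sigma\rangle=\frac{\kappa\langle U,U\rangle}{D_\sigma}=\frac k{2\gamma_1^2|D_\sigma|}.$$
For $t'\in I(t)$ we have $\dot z_2(t')=U+O(\theta)$. Since $f_2^\pm$ is orthogonal to $\dot z_2$, it follows that $\langle U,f_2^\pm(t')\rangle=O(\theta/r^2)$. Expanding $\langle P,P\rangle$ about $p_1+p_2$ and using (8) now gives (10).

The comparison with $|u|^2$ follows from the identity
$$\langle p_1,p_2\rangle^2-m_1^2m_2^2=(m_1m_2\gamma_1\gamma_2)^2\big(|u|^2-|u\times v_2|^2\big).$$
Finally, (11) follows from (10) and $\theta/r\le2r^{-1/2}(|u|^2+1/r)$. ∎

## 5. The two-body problem

### Proof of Theorem 2(a)

Uniqueness is Theorem 1. For existence we may enlarge $\rho$, because this shrinks $\mathcal S(\beta,\rho)$. Write $\gamma(\beta)=(1-\beta^2)^{-1/2}$, and choose $\beta_1\in(\beta_0,1)$ with
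$$\min(m_1,m_2)\,\gamma(\beta_1)>m\gamma(\beta_0)+1. \tag{12}$$

**Step 1: a truncated equation.** Fix a smooth, compactly supported map $\Theta:\mathbb R^3\to\mathbb R^3$ with $|\Theta|\le\beta$ and $\Theta(\eta)=\eta$ for $|\eta|\le\beta_1$. Fix a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

Let $(x^0,v^0)$ be the data. For $h\in\mathcal K$ define
$$\eta_i(t)=v_i^0+\int_0^th_i,\qquad x_i(t)=x_i^0+\int_0^t\Theta(\eta_i),\qquad Th=\chi(r/\rho)\,A[x],$$
with $Th=0$ where $r\le\rho$.

Then $x$ is a $\beta$-motion. Its accelerations $a_i=\Theta'(\eta_i)h_i$ satisfy $\sup|a|+\operatorname{Lip}a\le C$. By Lemma 2(b), and since $r$ is $2$-Lipschitz,
$$\sup|Th|+\operatorname{Lip}Th\le C/\rho\le1.$$
So $T$ maps $\mathcal K$ into itself. Convergence of $h$ in $\mathcal K$ implies convergence of $x$ in $C^2_{\rm loc}$. Lemmas 2(c) and 3 therefore give a fixed point $h$. Let $x$ be the corresponding motion.

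We have $a=0$ where $r\le\rho$, and $|a|\le C|A[x]|$ elsewhere. Lemma 2(a) first gives $|a|\le C/r$. Since $r(s)\asymp r(t)$, it then gives $|a|\le C/r^2$. Thus Lemma 6 applies, with constants independent of $\rho$ and of the data.

**Step 2: the truncation is never active.** Let
$$\Omega=\{t:\ r(t)>2\rho,\ |\eta_1(t)|<\beta_1,\ |\eta_2(t)|<\beta_1\}.$$
Since $\ell\le2r$, each of $(\mathrm I_K)$ and $(\mathrm{II}_K)$ implies $r(0)\ge K/2$. So $0\in\Omega$ if $K>4\rho$. Let $\Omega_0$ be the component of this open set that contains $0$.

On $\Omega_0$ we have $v_i=\eta_i$ and $a=h=A[x]$. By (7), the quantities $P$, $\mathcal L$ and $\mathcal E$ are constant there. The time component of (8) gives
$$m_1\gamma_1+m_2\gamma_2\le m\gamma(\beta_0)+C/\rho\le m\gamma(\beta_0)+1\quad\text{on }\Omega_0.$$
By (12), both speeds are bounded on $\Omega_0$ by a constant smaller than $\beta_1$.

Under $(\mathrm I_K)$, applying (9) at times $0$ and $t\in\Omega_0$ gives $2r(t)\ge\ell(t)\ge K/C-C$. Under $(\mathrm{II}_K)$, applying (11) at these two times gives $1/r(t)\le C/K$. In either case $r\ge3\rho$ on $\Omega_0$, provided $K$ is a sufficiently large multiple of $\rho$.

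A finite endpoint of $\Omega_0$ would therefore belong to $\Omega$, which is impossible. Hence $\Omega_0=\mathbb R$ and $x\in\mathcal S(\beta,\rho)$. ∎

### Proof of Theorem 2(b)

Let $x\in\mathcal S(\beta,\rho)$ with $\rho$ large. By Lemma 4, Lemma 6 applies. By (7), $\mathcal L$ and $\mathcal E$ are constant.

We first find an approximate closest approach. Put $\epsilon=(1+\inf r)^{-3}$ and choose $t_1$ with $r(t_1)\le1+\inf r$. Let $t_0$ minimize $r(t)+\epsilon\sqrt{1+(t-t_1)^2}$. Then $r(t_0)\le r(t_1)$, so $\epsilon\le r(t_0)^{-3}$. Consequently
$$|\dot r|\le r^{-3},\qquad\ddot r\ge-r^{-3}\qquad\text{at }t_0. \tag{13}$$

*Case 1: $|u|\ge r^{-3/4}$ at $t_0$.* Then $\ell(t_0)\ge r|u|-r|\dot r|\ge\rho^{1/4}-1$. By (9), the data satisfy $(\mathrm I_K)$ if $\rho$ is large.

*Case 2: $|u|<r^{-3/4}$ at $t_0$, and $k>0$.* By (11), $\mathcal E\le C/\rho$. By (11) again, the data satisfy $(\mathrm{II}_K)$ if $\rho$ is large.

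*Case 3: $|u|<r^{-3/4}$ at $t_0$, and $k<0$.* We show that this is impossible. At $t_0$ we have $\theta\le2r^{-3/4}$. Consider either term of the force on particle 1, and let $E_0$ be the field (1) with $b$ replaced by $0$. Taylor's formula and Lemma 4 give
$$R(n+\sigma w)=x_1(t_0)-x_2(s)-(t_0-s)w=y+O(1).$$
So $E_0=\lambda y+O(r^{-3})$ for a positive scalar $\lambda\asymp r^{-3}$.

Since $E_0$ is parallel to $n+\sigma w$, we have $-\sigma n\times E_0=w\times E_0$. Also $E=E_0+O(r^{-3})$ and $w=v+O(\theta)$. Hence $F=E+v\times B$ satisfies
$$F=E_0+v\times(v\times E_0)+O(\theta r^{-2}),$$
$$F-(v\cdot F)v=(1-|v|^2)\lambda y+O(\theta r^{-2}).$$
The same computation applies to particle 2, with $-y$ in place of $y$. As $k<0$,
$$\ddot r\le\frac{|u|^2}r+\frac yr\cdot(a_1-a_2)\le r^{-5/2}-\frac1{Cr^2}+Cr^{-11/4}.$$
For large $\rho$ this contradicts (13). ∎

### Proof of the Corollary

A motion $x$ solves (2) if and only if $c^{-2}x(c^3t)$ solves the equations with light speed $c$. Physical data $(\bar x,\bar v)$ thus correspond to the data $(c^2\bar x,\bar v/c)$ for (2). These have $\ell=c\bar\ell$ and $|u|^2+1/r=O(c^{-2})$. So Theorem 2(a) applies for large $c$.

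Suppose that the Kepler energy $\bar H$ of the physical data is negative. Constants may now depend on these data, but not on $c$. By Lemma 4, the speeds on $I(0)$ are $O(1/c)$. Hence $|D_\sigma|=r\,(1+O(1/c))$ at time $0$, and (10) gives
$$\mathcal E=2m\bar Hc^{-2}+O(c^{-3})\le-\frac1{Cc^2}.$$
At every time, (10) also gives $\mathcal E\ge|u|^2/C-C/r$. Therefore $r\le Cc^2$ and $|u|^2\le C/r$ for all $t$. By (9),
$$c/C\le\ell\le r|u|\le C\sqrt r.$$
So $r\asymp c^2$ for all $t$, which is the assertion in physical units. ∎

## 6. Many charges

### Proof of Theorem 3

Let $\nu_{ij}=(x_i-x_j)/r_{ij}$, and let $F_i(x)=\sum_{j\ne i}k_{ij}\nu_{ij}/r_{ij}^2$ be the instantaneous Coulomb force. The set
$$\mathcal K'=\Big\{h\in\mathcal K:\ \int_{\mathbb R}|h|\le\varepsilon\Big\}$$
is convex, and it is closed by Fatou's lemma. For $h\in\mathcal K'$, solve the ordinary differential equation
$$a_i=F_i(x)/m_i+h_i \tag{14}$$
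with the given Cauchy data. Put $(Th)_i=A_i[x]-F_i(x)/m_i$. A fixed point of $T$ gives a solution of (2).

**Energy bound.** Along (14), $|\dot H|=|\sum_i m_iv_i\cdot h_i|\le C\sqrt H\,|h|$. Hence $\sqrt H\le C\varepsilon$. Every term of $H$ is nonnegative, so $x$ exists for all time and
$$|\dot x|\le C\varepsilon,\qquad1/r\le C\varepsilon^2. \tag{15}$$
For small $\varepsilon$, $x$ is therefore a $\frac12$-motion with $\sup|a|\le2$ and $\operatorname{Lip}a\le2$. Lemma 2(b) gives $\sup|Th|+\operatorname{Lip}Th\le C\varepsilon^2\le1$.

**Integrated force bound.** We use a particle version of the interaction Morawetz inequality. Let
$$\Phi=\sum_{i<j}m_im_jr_{ij},\qquad\zeta_i=\sum_{l\ne i}m_l\nu_{il}.$$
Since $\ddot r_{ij}\ge\nu_{ij}\cdot(a_i-a_j)$,
$$\ddot\Phi\ge\sum_im_ia_i\cdot\zeta_i\ge\sum_{i<j}\frac{k_{ij}}{r_{ij}^2}\,\nu_{ij}\cdot(\zeta_i-\zeta_j)-C|h|.$$
For $l\ne i,j$ we have $\nu_{ij}\cdot(\nu_{il}-\nu_{jl})\ge0$, because the gradient of the convex function $|\cdot-x_l|$ is monotone. Thus $\nu_{ij}\cdot(\zeta_i-\zeta_j)\ge m_i+m_j$.

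By (15), $|\dot\Phi|\le C\varepsilon$. Integrating the inequality for $\ddot\Phi$ and then using (14) gives
$$\int_{\mathbb R}\sum_{i<j}r_{ij}^{-2}\,dt\le C\varepsilon,\qquad\int_{\mathbb R}|a|\,dt\le C\varepsilon. \tag{16}$$

**The fixed point.** By (15), $|Rn-(x_i(t)-x_j(t))|\le C\varepsilon R$. Since $G_\sigma(n,0,0)=n$, it follows that
$$R^{-2}G_\sigma(n,v,w)=r_{ij}^{-2}\big(\nu_{ij}+O(\varepsilon)\big).$$
Consequently
$$|Th(t)|\le C\varepsilon\sum_{i<j}r_{ij}(t)^{-2}+C\varepsilon^2\sum_{i\ne j,\ \sigma}|a(s_{ij}^\sigma(t))|.$$
Using (16) and $\dot s\asymp1$, we get $\int|Th|\le C\varepsilon^2\le\varepsilon$. So $T$ maps $\mathcal K'$ into itself.

By Gronwall's inequality for (14), convergence of $h$ in $\mathcal K'$ implies convergence of $x$ in $C^2_{\rm loc}$. Lemmas 2(c) and 3 give a fixed point. The stated bounds are (15) and (16). ∎

### Proof of Theorem 4

Here constants may depend on $(\bar x,\bar v)$. The hypotheses give
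$$|L(\bar x_i-\bar x_j)+t(\bar v_i-\bar v_j)|\asymp L+|t|.$$
Let
$$\mathcal K'=\{h\in\mathcal K:\ |h(t)|\le(L+|t|)^{-3/2}\text{ for all }t\}.$$
For $h\in\mathcal K'$, let $x$ have acceleration $h$ and Cauchy data $(L\bar x,\bar v)$. Put $Th=A[x]$.

We have $|\dot x-\bar v|\le2L^{-1/2}$. So for large $L$, $x$ is a $\beta$-motion and $r_{ij}(t)\asymp L+|t|$ for all $i\ne j$. Lemma 1(a) then gives $L+|s_{ij}^\sigma(t)|\asymp L+|t|$. By Lemma 2(a) and (b),
$$|Th(t)|\le C(L+|t|)^{-2},\qquad\operatorname{Lip}Th\le C/L.$$
For large $L$, $T$ therefore maps $\mathcal K'$ into itself. Lemmas 2(c) and 3 give a fixed point, which yields a solution with the stated decay.

Since $r_{ij}\asymp L+|t|$, there is $\Lambda$ independent of $L$ such that this solution lies in $\mathcal S(\beta,\rho_0(\beta,\Lambda),\Lambda)$ for all large $L$. Theorem 1 gives uniqueness. ∎

**Remark.** The equality of the advanced and retarded weights in (2) is used only in Sections 4 and 5. Theorems 1, 3 and 4 hold, with the same proofs, for any two nonnegative weights of sum $1$. This includes the purely retarded Synge equations.
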